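\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bemph}[1]{\textbf{\textup{#1}}}
\newcommand{\step}[1]{\smallskip\noindent\bemph{#1}}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\hu}{\hat u}
\newcommand{\bxi}{\bar\xi}
\newcommand{\astar}{\alpha_\star}
\newcommand{\albd}{\alpha_{\textup{lbd}}}
\newcommand{\Rec}{\mathbf R}
\newcommand{\Wa}{\mathcal W}
\newcommand{\Ent}{\mathcal H}
\newcommand{\tO}{\tilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ksat}{\textup{$k$-\textsc{sat}}}
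\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The scaling window of random $k$-SAT is Gaussian for large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limiting shape of the satisfiability transition in random $\ksat$ for every $k$ above an absolute constant. Let $H_n$ be the number of random clauses on $n$ variables needed to produce an unsatisfiable formula. We prove that $(H_n-\astar n)/\sqrt n$ converges to a centered Gaussian. Here $\astar$ is the threshold of Ding, Sly and Sun, and the variance is positive and given explicitly by survey propagation. Earlier results gave the order of the width of the window, but located it only to within $o(n)$ and gave no limit law. We also show that the number of solution clusters is asymptotically log-normal, with the growth rate predicted in physics. The proof is a quantitative cavity computation for the uniform measure on clusters.
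\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A random constraint satisfaction problem tends to be solvable when its constraints are few, and unsolvable when they are many. One can ask where the change happens, how wide the \bemph{scaling window} is in which it happens, and what shape the probability of satisfiability has inside the window. For random $\ksat$, the location is known to first order, and the order of the width is known. This paper determines the shape for large $k$, and locates the window with an error smaller than its width.

\subsection{Main result}
Take $n$ boolean variables. A \bemph{random $j$-clause} is the \textsc{or} of $j$ literals, drawn independently and uniformly from the $2n$ possibilities. Let $a_1,a_2,\ldots$ be independent random $k$-clauses, and let $H_n$ be the least $m$ for which $a_1\wedge\cdots\wedge a_m$ is unsatisfiable. The theorem of Ding, Sly and Sun \cite{DSS} says that for large $k$ we have $H_n/n\to\astar$ in probability, for an explicit constant $\astar$ recalled in \S\ref{ss:explicit}.

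\begin{maintheorem}[\bemph{main theorem}]\label{t:main}
There is an absolute constant $k_0$ such that for every $k\ge k_0$,
\[
\frac{H_n-\astar n}{\sqrt n}\ \Longrightarrow\ \mathcal N(0,\sigma^2)\qquad(n\to\infty),
\]
where $\sigma\in(0,\infty)$ is given by \eqref{e:sigma}. Equivalently, for each real $t$, a formula of $\lfloor\astar n+t\sqrt n\rfloor$ random clauses is satisfiable with probability tending to $\int_{t/\sigma}^\infty(2\pi)^{-1/2}e^{-s^2/2}\,ds$.
\end{maintheorem}

The same holds if each clause is drawn on $k$ distinct variables (Remark~\ref{r:distinct}).

The proof works by counting clusters of solutions. Join two solutions of a formula $G$ if they differ in fewer than a quarter of the variables. We call the connected components \bemph{clusters}, and write $\Omega(G)$ for their number. A literal is \bemph{frozen false} in a cluster if it is false in every solution of that cluster. Let $\Gamma_1<\Gamma_2<\cdots$ be the points of an independent Poisson process of rate one, and let $G_{n,\alpha}$ consist of the clauses $a_i$ with $\Gamma_i\le n\alpha$. Put $\albd=2^k\ln2-2$. The quantities $\Phi,\tau,\mu_\alpha$ below are defined in \S\ref{ss:explicit}.

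\begin{maintheorem}[\bemph{clusters}]\label{t:clusters}
Let $k\ge k_0$ and $\albd\le\alpha<\astar$. Then
\[
\frac{\ln\Omega(G_{n,\alpha})-n\Phi(\alpha)}{\sqrt n}\ \Longrightarrow\ \mathcal N(0,\tau(\alpha)^2).
\]
Moreover, the fraction of clusters in which a uniformly random literal is frozen false converges in law to $\mu_\alpha$.
\end{maintheorem}

One would like Theorem~\ref{t:main} for every $k\ge3$. We do not prove this: our a priori estimates and contraction bounds need $k$ large, and we have not computed $k_0$. For small $k$, even the equality of the threshold with $\astar$ remains open.

\subsection{Prior rigorous results}
Friedgut \cite{Fri} showed that $H_n/n$ concentrates around a sequence that might depend on $n$. Coja-Oghlan and Panagiotou \cite{COP} proved satisfiability up to density $2^k\ln2-\frac12(1+\ln2)-o_k(1)$. The exact threshold for large $k$ was then obtained in \cite{DSS}, by a second moment computation conditioned on local neighborhoods. Recently Carenini \cite{Car} proved that a limiting threshold exists for every $k\ge3$, and another proof was given by OpenAI \cite{OAIa}. Panchenko \cite{Pan} characterized this threshold by the zero-temperature M\'ezard--Parisi formula. Achlioptas and Vorobyev \cite{AV} proved that it is at most $\astar$ for every $k\ge3$.

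Wilson \cite{Wil} showed that the window has width at least of order $\sqrt n$ clauses. After a polynomial upper bound in \cite{Car}, the matching estimate $\Var H_n=\Theta(n)$ was proved in \cite{OAIb,OAIc}. These bounds concern deviations of $H_n$ from its own mean. To our knowledge, for no $k\ge3$ was it known that $H_n\ge\astar n-n^{1-c}$ with high probability for some $c>0$, or that the window has a limiting shape. Finite-size scaling was understood for $2$-\textsc{sat} \cite{BBCKW} and for a configuration model of \textsc{xorsat} \cite{Gos}.

\subsection{Explicit threshold and variance}\label{ss:explicit}
We recall the \bemph{survey propagation} recursion of \cite{MPZ,MMZ}. Let $\alpha\in I=[\albd,2^k\ln2]$ and $d=k\alpha/2$. Given a law $\mu'$ on $[0,1)$, take independent families $A^+,A^-$, each with $\Pois(d)$ members. For each member $a$, let $\hu_a$ be the product of $k-1$ fresh samples from $\mu'$. Set
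\begin{equation}\label{e:sp}
\Pi^\pm=\prod_{a\in A^\pm}(1-\hu_a),\qquad z=\Pi^++\Pi^--\Pi^+\Pi^-,\qquad \eta=\frac{\Pi^+(1-\Pi^-)}{z}.
\end{equation}
Here $A^+$ and $A^-$ stand for the clauses containing a literal and its negation, and $\eta$ predicts the fraction of clusters in which that literal is frozen false. Write $\Rec\mu'$ for the law of $\eta$. With $\eta_1,\ldots,\eta_k$ independent of law $\mu'$, let
\[
\Lambda(\mu')=-\E\ln(1-\eta_1\cdots\eta_k),\qquad \Sigma_\alpha(\mu')=\E\ln z+(k-1)\alpha\Lambda(\mu').
\]
Consider the Galton--Watson tree in which each variable has $\Pois(k\alpha)$ child clauses, each clause has $k-1$ child variables, and signs are uniform. Running \eqref{e:sp} from the value $1/2$ at depth $r$ gives a root value $\eta^r$, of law $\mu^r=\Rec^r\delta_{1/2}$.

\begin{ppn}[{\cite[Propositions 1.1--1.2, Lemmas 4.12 and 4.27]{DSS}}]\label{p:tree}
For large $k$, uniformly in $\alpha\in I$ and $r\ge0$,
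\[
\E(\eta^r-\tfrac12)^2=O(2^{-k/2}),\qquad \E(1-\eta^r)^{-10}=O(1),\qquad \|\eta^{r+1}-\eta^r\|_2=O(2^{-kr/7}).
\]
The law $\mu=\mu_\alpha$ of $\eta^\infty=\lim\eta^r$ satisfies $\Rec\mu=\mu$. The function $\Phi(\alpha)=\Sigma_\alpha(\mu_\alpha)$ is strictly decreasing on $I$, and has a unique zero $\astar$.
\end{ppn}

The first two bounds come from integrating the tail estimates in \cite[Lemma 4.12]{DSS}. The zero lies in the interior of $I$; see \cite[Theorem 2]{AV}. We write $\lambda(\alpha)=\Lambda(\mu_\alpha)$.

To define the variance, fix $s\in[0,1]$ and grow a tree in which each variable has independent $\Pois(k\alpha s)$, $\Pois(k\alpha(1-s))$ and $\Pois(k\alpha(1-s))$ child clauses of colors $0$, $1$ and $2$. Computing $\eta^\infty$ once from colors $\{0,1\}$ and once from colors $\{0,2\}$ gives a pair $(\eta,\eta')$. For $k$ independent such pairs let $X_s=-\ln(1-\eta_1\cdots\eta_k)$ and $X_s'=-\ln(1-\eta'_1\cdots\eta'_k)$. Then
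\begin{equation}\label{e:sigma}
\tau(\alpha)^2=\alpha\int_0^1\E[X_sX'_s]\,ds,\qquad
\sigma^2=\frac{\tau(\astar)^2}{\lambda(\astar)^2}-\astar=\frac{\astar}{\lambda(\astar)^2}\int_0^1\Cov(X_s,X_s')\,ds\,\Big|_{\alpha=\astar}.
\end{equation}

\subsection{Proof overview}
Near the threshold, two solutions are either very close or nearly orthogonal. Hence, with our coarse notion of cluster, a new clause never splits a cluster. It destroys precisely those in which all its literals are frozen false. A new variable is harder to analyze, because its clauses could interact through the unfrozen variables of a cluster. We show that a typical cluster, projected onto a few random coordinates, is a product set. This rules out the instability known in physics as bug proliferation \cite{MPR,MMZ}.

We then show that the uniform measure on clusters is described by survey propagation, up to a mean square error of about $n^{-0.9}$, for as long as many clusters remain. The argument is a cavity contraction in the spirit of Talagrand's treatment of $\ksat$ at high temperature \cite{Tal}. We compute $\E\ln(1+\Omega)$ by adding one variable at a time, as in the scheme of Aizenman, Sims and Starr \cite{ASS}. First-order errors cancel in this scheme, which brings the total error below $\sqrt n$. The fluctuations are obtained from a martingale; a related argument with coupled trees gives the log-normal law for the number of $2$-\textsc{sat} solutions \cite{CCM}. Finally we add clauses until the clusters run out.

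From \cite{DSS} we use only Proposition~\ref{p:tree}. The only satisfiability result we need as input is that of \cite{COP}. In particular we obtain a new proof of the main theorem of \cite{DSS}.

\section{Regular formulas and proof outline}\label{s:outline}

In this section we fix notation, state the main propositions, and deduce Theorem~\ref{t:main} from them.

\subsection{Conventions}\label{ss:conv}
Throughout, $k$ is large, $\alpha\in I$, and estimates are uniform in $\alpha$. Constants in $O(\cdot)$ are absolute, and those in $O_k(\cdot)$ may depend on $k$. We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le n^{\delta(k)}Y$ for all $n\ge n_0(k)$, where $\delta(k)\to0$ as $k\to\infty$. Set
\[
\ep=2^{-k/3},\qquad \ell=n^{0.45},\qquad r_n=\lceil(8/k)\log_2n\rceil,\qquad f(G)=\ln(1+\Omega(G)).
\]
Note that $k^{O(r_n)}\lesssim1$. For a constraint $\varphi$, let $\Omega(G;\varphi)$ count the clusters that \bemph{meet} $\varphi$, meaning that they contain a solution satisfying $\varphi$. We write $\avg_x$ for the average over literals, and $G-v$ for $G$ without the variable $v$ and its clauses.

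Let $G^{[m]}$ be the subformula of $G_{n,\alpha}$ induced on $m$ fixed variables. We always have $m=n-O_k(\ln n)$, and statements about $G^{[m]}$ hold for any choice of the implied constant. If $x$ is a literal of a variable $v$ of $G^{[m]}$, the clauses containing $x$ and $\neg x$ leave families $A^+$ and $A^-$ of shorter clauses when $v$ is erased. We call $v$ \bemph{ideal} if these are independent families of $\Pois(d)$ random $(k-1)$-clauses on the remaining variables. Outside an event of probability $O_k(n^{-1}\ln n)$, any one or two given variables can be coupled to independent ideal ones. On that coupling event we may also require that their shortened clauses contain at most $(\ln n)^2$ literals in all, on distinct variables.

We use repeatedly the Mecke formula: if $A$ is a family of $\Pois(d)$ independent clauses, then $\E\sum_{a\in A}F(a,A\setminus a)=d\,\E F(a,A)$, where $a$ on the right is a fresh clause.

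\subsection{Regular formulas}
\begin{dfn}
A formula on $m$ variables is \bemph{regular} if
\begin{enumerate}[(i)]
\item the Hamming distance between any two solutions is at most $\ep m/10$, or is within $\ep m$ of $m/2$; and
\item in every cluster, all but at most $\ep m$ variables are constant.
\end{enumerate}
\end{dfn}

\begin{lem}[proved in \S\ref{ss:regular}]\label{l:regular}
The formula $G^{[m]}$ is regular except with probability exponentially small in $n$.
\end{lem}

Let $G$ be regular, and let $G'$ be obtained by adding clauses and at most two variables. By (i), restriction identifies the clusters of $G'$ with those clusters of $G$ that contain a solution extending to $G'$. In particular $\Omega(G')\le\Omega(G)$, and $G'$ is regular if no variable was added. By (ii), the fraction of literals frozen false in a cluster lies in $[(1-\ep)/2,1/2]$. Thus, for each cluster $C$,
\begin{equation}\label{e:kill}
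\P\big(C\text{ meets a conjunction of $\Pois(t)$ random $j$-clauses}\big)\le\exp\{-t((1-\ep)/2)^j\}.
\end{equation}

\subsection{Proof of the main theorem}
\begin{ppn}[proved in \S\ref{ss:stationary}]\label{p:analytic}
On $I$ the function $\lambda$ is continuous and positive, and $\Phi'=-\lambda$. Also $0<\sigma<\infty$.
\end{ppn}

\begin{ppn}[proved in \S\ref{ss:collapse}: no sudden collapse]\label{p:collapse}
Let $G'$ be obtained from $G=G^{[m]}$ by adding the next variable with its clauses, or one random $k$-clause, or a Poisson number of random $k$-clauses with mean at most $k2^k$. Then $|f(G')-f(G)|=O_k(\ln n)$ with probability at least $1-n^{-5}$.
\end{ppn}

Since $0\le f\le n$, it follows that for any event $\mathcal B$ and $p\in\{1,2\}$,
\begin{equation}\label{e:collapse}
\E\big[|f(G')-f(G)|^p;\mathcal B\big]\lesssim\P(\mathcal B)+n^{-3}.
\end{equation}
Let $\gamma(G)$ be the mean of $f(G\wedge a)-f(G)$ over a random $k$-clause $a$.

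\begin{ppn}[proved in \S\ref{ss:increments}: cost of a clause]\label{p:drift}
For $G=G_{n,\alpha}$ we have $\E[|\gamma(G)+\lambda(\alpha)|;f(G)\ge2\ell]\lesssim n^{-0.45}$.
\end{ppn}

\begin{ppn}[proved in \S\ref{ss:clt}: fluctuations]\label{p:clt}
If $\albd\le\alpha_n\le\astar-n^{-0.1}$ and $\alpha_n\to\alpha$, then
\[
\big(f(G_{n,\alpha_n})-n\Phi(\alpha_n)\big)/\sqrt n\ \Longrightarrow\ \mathcal N(0,\tau(\alpha)^2).
\]
\end{ppn}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\alpha_n=\astar-n^{-0.1}$, and let $\mathcal Z_n$ be the random variable in Proposition~\ref{p:clt}.

\step{Step 1. The density at which few clusters remain.} Let $\alpha^\dagger$ be the first $\alpha\ge\alpha_n$ with $f(G_{n,\alpha})<2\ell$, capped at $\astar+n^{-0.1}$. The process
\[
f(G_{n,\alpha})-f(G_{n,\alpha_n})-n\int_{\alpha_n}^\alpha\gamma(G_{n,\alpha'})\,d\alpha'
\]
is a martingale in $\alpha$. By \eqref{e:collapse} its variance at the cap is $\tO(n^{0.9})$. By Proposition~\ref{p:drift}, replacing $\gamma$ by $-\lambda$ up to time $\alpha^\dagger$ costs $\tO(n\cdot n^{-0.1}\cdot n^{-0.45})$ in $L^1$. As $\Phi'=-\lambda$, we get
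\[
f(G_{n,\alpha^\dagger})=\sqrt n\,\mathcal Z_n+n\Phi(\alpha^\dagger)+o_\P(\sqrt n).
\]
The left side is nonnegative, so with high probability the cap is not reached. Then the left side is less than $2\ell=o(\sqrt n)$. Proposition~\ref{p:analytic} now gives $\sqrt n(\alpha^\dagger-\astar)=\mathcal Z_n/\lambda(\astar)+o_\P(1)$.

\step{Step 2. Extinction.} With high probability $\alpha^\dagger>\alpha_n$, so the formula is satisfiable at all densities below $\alpha^\dagger$. At density $\alpha^\dagger$ it is regular with fewer than $e^{2\ell}$ clusters. By \eqref{e:kill}, these are all destroyed with high probability by the next $\Pois(3^{k+1}\ell)$ clauses. Hence $\Gamma_{H_n}=n\alpha^\dagger+o_\P(\sqrt n)$, and
\[
(\Gamma_{H_n}-\astar n)/\sqrt n\ \Longrightarrow\ \mathcal N(0,\sigma^2+\astar).
\]

\step{Step 3. Removing the Poisson clock.} The $\Gamma_i$ are independent of $H_n$, and $H_n/n\to\astar$ in probability. So given $H_n$, the variable $(\Gamma_{H_n}-H_n)/\sqrt n$ is asymptotically $\mathcal N(0,\astar)$. Therefore the characteristic function of $(H_n-\astar n)/\sqrt n$, multiplied by $e^{-\astar t^2/2}$, converges to $e^{-(\sigma^2+\astar)t^2/2}$.
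\end{proof}

\section{Geometry of clusters}\label{s:geometry}

This section contains the arguments that do not involve surveys:
\begin{enumerate}[--]
\item In \S\ref{ss:regular} we prove Lemma~\ref{l:regular}.
\item In \S\ref{ss:collapse} we prove Proposition~\ref{p:collapse}.
\item In \S\ref{ss:product} we show that most clusters look like product sets on random coordinates.
\end{enumerate}

\subsection{Regularity}\label{ss:regular}
First moment arguments of the following kind go back to \cite{MMoZ,ART}.

\begin{proof}[Proof of Lemma~\ref{l:regular}]
The clause density of $G^{[m]}$ is at least $2^k\ln2-3$. Let $\Ent$ be the binary entropy function. The expected number of pairs of solutions agreeing on $ym$ variables is at most
\[
\exp\big\{m[\Ent(y)-\ln2+y^k\ln2+6\cdot2^{-k}]\big\}.
\]
We check that the bracket is uniformly negative for the values of $y$ excluded by (i). If $y\le1-k^{-1/2}$ and $|y-1/2|\ge\ep$, use $\ln2-\Ent(y)\ge2(y-1/2)^2$, treating $y\le0.6$ and $y>0.6$ separately. If $y=1-t$ with $\ep/10\le t\le k^{-1/2}$, the bracket is at most $\Ent(t)-(1-e^{-kt})\ln2+6\cdot2^{-k}$. For $t\ge1/k$ this is at most $-0.4$. For $t\le1/k$, use $\Ent(t)\le t(4+\frac k3\ln2)$ and $1-e^{-kt}\ge kt/2$. This proves (i).

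Suppose (i) holds but (ii) fails for the cluster of a solution $\varsigma$. Taking a union of sets on which $\varsigma$ differs from other members of its cluster, we find a set $S$ of $sm$ variables with $\ep\le s\le2\ep$. Each variable of $S$ is flipped by some solution that agrees with $\varsigma$ off $S$. So no clause has exactly one true literal under $\varsigma$, with that literal on $S$ and all the others off $S$. The expected number of such pairs $(\varsigma,S)$ with given $s$ is at most
\[
\exp\big\{m\big[\ln2+\Ent(s)-(\ln2-3\cdot2^{-k})(1+ks(1-s)^{k-1})\big]\big\}.
\]
As $\Ent(s)\le s(1+\frac k3\ln2)$, this is exponentially small.
\end{proof}

\subsection{No sudden collapse}\label{ss:collapse}
We impose the new clauses one at a time. A clause that would destroy too many clusters is instead satisfied by removing one of its variables, which creates further clauses to be imposed. This branching is subcritical. The trade between a variable and its shortened clauses is also used in \cite{Car,OAIa}.

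\begin{proof}[Proof of Proposition~\ref{p:collapse}]
Let $D=k2^k$ and $T=\lceil30D\ln n\rceil$. A \bemph{fresh} clause for a formula $G$ is made by drawing $k-1$ independent uniform literals on a fixed set of at most $n$ variables that contains those of $G$, and discarding the literals not on variables of $G$. Let $\pi(t,i)$ be the supremum of the probability of the failure event
\[
\Omega(G;\varphi)\ge4^t/\ep\quad\text{and}\quad\Omega(G;\varphi\wedge\psi)<4^{-t}\,\Omega(G;\varphi).
\]
The supremum is over $G=G^{[m']}$ with $m-(T-t)\le m'\le m$, over deterministic constraints $\varphi$ on at most $k(T-t)$ variables, and over conjunctions $\psi$ of $i$ independent fresh clauses. Clearly $\pi(t,0)=0$.

Call a literal $y$ \bemph{unpopular} if $\Omega(G;\varphi\wedge y)<\Omega(G;\varphi)/4$. If $G$ is regular and $\Omega(G;\varphi)\ge1/\ep$, at most a $6\ep$ fraction of literals are unpopular. To see this, choose a solution satisfying $\varphi$ in each cluster that meets $\varphi$, and regard these as $\pm1$ vectors. Their mean has normalized squared length at most $3\ep$ by (i), while each unpopular literal gives a coordinate of absolute value above $1/2$.

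Now let $t,i\ge1$ and write $\psi=a\wedge\psi'$. Except with probability $n^{-10}$, one of the first $\lfloor k/2\rfloor$ draws for $a$ is a literal on a variable of $G$ not appearing in $\varphi$. Let $x$ be the first such literal, and $v$ its variable. There are two cases.
\begin{enumerate}[--]
\item Suppose $\Omega(G;\varphi\wedge a)\ge\Omega(G;\varphi)/4$. Then failure implies failure at level $t-1$ for $(G,\varphi\wedge a,\psi')$.
\item Otherwise each of the remaining draws for $a$ is unpopular or discarded. Given $(G,x,\psi')$ with $G$ regular and $\Omega(G;\varphi)\ge1/\ep$, this has probability at most $\ep'=(7\ep)^{k/3}$. Let $A$ be the conjunction of the clauses of $G$ containing $\neg x$. Discard the literals on $v$ from $A$ and $\psi'$. If $G-v$ is regular, then setting $x$ true shows that
\[
\Omega(G;\varphi\wedge\psi)\ge\Omega(G-v;\varphi\wedge A\wedge\psi'),\qquad\Omega(G;\varphi)\le\Omega(G-v;\varphi).
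\]
So failure implies failure at level $t-1$ for $(G-v,\varphi,A\wedge\psi')$, an event not involving the remaining draws for $a$.
\end{enumerate}
By marking a position that holds $\neg x$, we see that $A$ is stochastically contained in a family of $P\sim\Pois(D/2)$ fresh clauses for $G-v$. Therefore
\[
\pi(t,i)\le\pi(t-1,i-1)+\ep'\,\E\pi(t-1,i-1+P)+2n^{-10}.
\]
Put $B=1+1/D$, so that $\E B^P<2$. Since $D\ep'$ is tiny, $(1+2\ep')/B\le1-1/(3D)$. By induction,
\[
\pi(t,i)\le B^i(1-1/(3D))^t+2t(1+\ep')^tn^{-10}.
\]
In particular $\pi(T,i)\le B^in^{-10}+n^{-8}$. In each case of the proposition, $\Omega(G')\ge\Omega(G;\psi)$ on the regular event, where $\psi$ consists of one or of $\Pois(D)$ fresh clauses. (For a new variable, fix its value as above.) So with probability at least $1-n^{-5}$, either $\Omega(G')\le\Omega(G)<4^T/\ep$, or $4^{-T}\Omega(G)\le\Omega(G')\le\Omega(G)$.
\end{proof}

\subsection{Product structure}\label{ss:product}
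For a set $C$ of assignments, let $C|_U$ be its projection onto the variables $U$, and let $C\wedge\varphi$ be the subset satisfying $\varphi$.

\begin{ppn}\label{p:product}
Let $U$ consist of at most $(\ln n)^2$ independent uniform variables, independent of $G=G^{[m]}$. Let $\beta$ be the fraction of clusters $C$ for which $C|_U\ne\prod_{v\in U}C|_{\{v\}}$, with $\beta=0$ if $G$ is unsatisfiable. Then $\E\beta\lesssim1/n$.
\end{ppn}

\begin{proof}
Say a literal $x$ is \bemph{tied to $U$} in $C$ if $\varnothing\ne(C\wedge x)|_U\ne C|_U$. With $x$ a uniform literal and $0/0=0$, let
\[
b(m,u)=\sup_{U,\varphi}\ \E\,\frac{\#\{C:\ C\text{ meets }\varphi\wedge x,\ \text{and }x\text{ is tied to }U\text{ in }C\}}{\Omega(G^{[m]};\varphi\wedge x)}.
\]
The supremum is over deterministic sets $U$ of at most $u$ variables and constraints $\varphi$ on $U$. If no literal of a variable in our list is tied to the preceding variables, the projection is a product. So, taking $\varphi$ trivial, it suffices to prove $b(m,(\ln n)^2)\lesssim1/n$. This follows from $\lceil\ln n\rceil$ iterations of the inequality
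\begin{equation}\label{e:tied}
b(m,u)\le O(k^22^{-k})\,b(m-1,u+k\ln n)+O_k((u+\ln n)/n),
\end{equation}
which we now prove.

At the cost of the last term, we may assume that the variable $v$ of $x$ is ideal and outside $U$, that $|A^-|\le\ln n$, and that $G^-=G^{[m]}-v$ is regular. The denominator is then $\Omega(G^-;\varphi\wedge A^-)$. The cluster of $G^{[m]}$ that comes from a cluster $C$ of $G^-$ projects on $U$ to $(C\wedge A^-)|_U\cup(C\wedge A^+)|_U$, and the first of these sets corresponds to $x$ being true. So if this cluster is counted in the numerator, then
\begin{equation}\label{e:tied.conditions}
C\text{ meets }\varphi\wedge A^-,\qquad(C\wedge A^-)|_U\ne C|_U,
\end{equation}
and moreover $C$ meets $A^+$. Neither \eqref{e:tied.conditions} nor the denominator involves $A^+$. By \eqref{e:kill}, averaging over $A^+$ therefore gains a factor $O(2^{-k})$.

For $a\in A^-$ let $U_a$ consist of $U$ and the variables of $A^-\setminus a$. If $(C\wedge a)|_{U_a}=C|_{U_a}$ for all $a$, we could satisfy the clauses of $A^-$ in turn without changing the values on $U$. So \eqref{e:tied.conditions} implies that some $a$ has $(C\wedge a)|_{U_a}\ne C|_{U_a}$. No literal of this $a$ is frozen true in $C$. Some literal $y$ of $a$ is such that $C$ meets $\varphi\wedge(A^-\setminus a)\wedge y$, and this $y$ is tied to $U_a$.

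Sum over $a$ and $y$, and in each term lower the denominator to $\Omega(G^-;\varphi\wedge(A^-\setminus a)\wedge y)$. Apply the Mecke formula and average over the other $k-2$ literals of $a$. Each of them fails to be frozen true with probability at most $(1+\ep)/2$. The result is at most
\[
d(k-1)((1+\ep)/2)^{k-2}\,b(m-1,u+k\ln n)=O(k^2)\,b(m-1,u+k\ln n).
\]
Together with the factor $O(2^{-k})$ this proves \eqref{e:tied}.
\end{proof}

\section{Survey propagation}\label{s:surveys}

In \S\ref{ss:stationary} we study the recursion \eqref{e:sp} on laws. In \S\ref{ss:graph} we run it on the random formula. Neither part involves the solutions of the formula.

\subsection{Lipschitz bounds and stationarity}\label{ss:stationary}
We use the coordinate $Y=-\ln(1-\eta)$, and write $\Wa$ for the $1$-Wasserstein distance in this coordinate. Each power $\eta^j$ is a $1$-Lipschitz function of $Y$. All laws below have $\E\eta\le1/2$; by the symmetry between $A^+$ and $A^-$, this holds for every law $\Rec\mu'$.

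In \eqref{e:sp}, the output $Y=\ln(z/\Pi^-)$ has derivative at most one in absolute value with respect to each of $\ln\Pi^\pm$. The derivative of $-\ln(1-\prod_i\eta_i)$ with respect to $Y_j$ lies between $0$ and $\prod_{i\ne j}\eta_i$. Suppose we feed \eqref{e:sp} with independent copies of a coupled pair of inputs. Changing the inputs one at a time, and using $2d(k-1)2^{-(k-2)}\le3k^2$, we find
\begin{equation}\label{e:lip}
\E|Y_{\rm out}-Y'_{\rm out}|\le3k^2\,\E|Y_{\rm in}-Y'_{\rm in}|,\qquad\text{so}\qquad\Wa(\Rec\mu',\Rec\mu'')\le3k^2\,\Wa(\mu',\mu'').
\end{equation}
Similarly $\Lambda$ is $k$-Lipschitz. Proposition~\ref{p:tree} and the Cauchy--Schwarz inequality give $\Wa(\mu^r,\mu)=O(2^{-kr/7})$.

\begin{dfn}\label{d:good}
A law on $[0,1)$ with moments $q_j=\E\eta^j$ is \bemph{good} if $q_1\le1/2$, $\E(\eta-1/2)^2\le\ep$, and
\[
q_j^{k-3}\le3^{-k}j^{-\sqrt k/2}\qquad\text{for all }j\ge2.
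\]
\end{dfn}

The law $\mu$ is good. So is any law $\mu'$ on $[0,1-1/n]$ with $q_1\le1/2$ and $\Wa(\mu',\mu^r)\le n^{-\delta_0}$ for some $r$, where $\delta_0=k^{-1/4}$. Indeed, Proposition~\ref{p:tree} gives the second condition, and with it $q_j\le q_2\le1/4+\ep$ for $j\ge2$. It also gives $q_j\le\min\{O(1/j)+n^{-\delta_0},e^{-j/n}\}=O(j^{-\delta_0/2})$. Apply this last bound to $\lceil k^{3/4}\rceil$ of the $k-3$ factors, and the bound $1/4+\ep$ to the rest. The same argument applies to $\mu$.

For a good input law and $p=\lfloor\sqrt k/4\rfloor$,
\begin{equation}\label{e:ztail}
\E z^{-p}\le\E(\Pi^+)^{-p}=\exp\Big\{d\sum_{j\ge1}\binom{j+p-1}{j}q_j^{k-1}\Big\}=O_k(1).
\end{equation}
In particular $\P(z<n^{-\delta_0})\le n^{-2}$.

\begin{lem}\label{l:stationary}
If $\mu'$ is good, then $\Sigma_\alpha(\mu')=\Phi(\alpha)+O_k(\Wa(\mu',\mu)^2)$.
\end{lem}

\begin{proof}
Let $\mu_t=(1-t)\mu+t\mu'$. Let $q_j(t)$ and $\hat q_j(t)$ be the moments of $\mu_t$ and $\Rec\mu_t$. Adding a clause to $A^+$ multiplies $z$ by $1-\eta\hu$, and symmetrically for $A^-$. Differentiating in the Poisson intensity and expanding the logarithms gives
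\[
\frac d{dt}\Sigma_\alpha(\mu_t)=k(k-1)\alpha\sum_{j\ge1}\frac{q_j(t)^{k-2}}j\,\big(q_j(t)-\hat q_j(t)\big)\,q_j'(t).
\]
Here $|q_j'|\le\Wa(\mu',\mu)$. Also $|q_j-\hat q_j|\le(3k^2+1)\Wa(\mu',\mu)$, by \eqref{e:lip} and $\Rec\mu=\mu$. The remaining series converges because $\mu$ and $\mu'$ are good.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:analytic}]
An extra clause changes $Y_{\rm out}$ by at most $-\ln(1-\hu)$. So by \eqref{e:lip}, the laws $\mu^r$ at densities $\alpha$ and $\alpha'$ are within distance $O_k((3k^2)^r|\alpha-\alpha'|)$. Choosing $r$ with $2^{-kr/7}\approx|\alpha-\alpha'|$ gives $\Wa(\mu_\alpha,\mu_{\alpha'})=O_k(|\alpha-\alpha'|^{3/4})$. Thus $\lambda$ is continuous, and it is clearly positive. By Lemma~\ref{l:stationary} at density $\alpha'$, we have $\Phi(\alpha')=\Sigma_{\alpha'}(\mu_\alpha)+o(|\alpha-\alpha'|)$. Since $\Rec\mu_\alpha=\mu_\alpha$, the derivative of $\Sigma_{\alpha'}(\mu_\alpha)$ at $\alpha'=\alpha$ is $-k\lambda+(k-1)\lambda=-\lambda$.

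The variables $X_s,X_s'$ have a common law that does not depend on $s$ and has all moments. This law is nondegenerate, because $\mu$ has an atom at zero and $\mu\ne\delta_0$. Given the components of color $0$ at the roots, $X_s$ and $X_s'$ are independent and identically distributed, so their covariance is nonnegative. As $s\uparrow1$ the two recursions agree to any fixed depth with probability tending to one. By Proposition~\ref{p:tree} the covariance then tends to $\Var X_1>0$. Hence $0<\sigma<\infty$.
\end{proof}

\subsection{Surveys on the random formula}\label{ss:graph}
We define surveys by deleting variables, as in Weitz's recursion \cite{Wei}; this makes the definition exact in the presence of cycles. Put $\eta_x^0(G)=1/2$. For a literal $x$ on the variable $v$, let $\eta^{r+1}_x(G)$ be the minimum of $1-1/n$ and the output of \eqref{e:sp}, computed with
\[
\hu_a=\prod_{y\in a}\eta^r_y(G-v),\qquad a\in A^\pm.
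\]
Clauses in which $v$ occurs more than once are ignored here. Then $\eta^r_x+\eta^r_{\neg x}\le1$ and $0\le Y_x^r\le\ln n$. Let $\mu_G^r$ be the empirical law of the $\eta^r_x(G)$.

\begin{lem}\label{l:surveys}
Let $G=G^{[m]}$ and $r\le r_n$.
\begin{enumerate}[(a)]
\item For any fixed variable $v'$, averaging over the literals of $G-v'$, we have $\E\avg_x|Y^r_x(G)-Y^r_x(G-v')|\lesssim1/n$.
\item We have $\E\Wa(\mu_G^r,\mu^r)^2\lesssim1/n$. Hence $\mu^r_G$ is good except with probability $\tO(1/n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J_r(m)$ be the expectation in (a), so $J_0=0$. A given variable $v$ shares a clause with $v'$ with probability $O_k(1/n)$. Otherwise we condition on $G-v$ and apply \eqref{e:lip}. This gives $J_{r+1}(m)\le3k^2J_r(m-1)+\tO(1/n)$, and (a) follows.

For (b) we use an exchangeability argument in the style of \cite{Cha}. Let $\kappa_G$ be the law $\Rec\mu_G^r$ truncated at $1-1/n$, and let $D_G(t)=\mu_G^{r+1}(Y\le t)-\kappa_G(Y\le t)$. For a uniform literal $x$, on the variable $v$,
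\[
\E\int_0^{\ln n}D_G(t)^2\,dt=\E\int_0^{\ln n}D_G(t)\Big(\one\{Y_x^{r+1}(G)\le t\}-\kappa_G(Y\le t)\Big)dt.
\]
By (a) and \eqref{e:lip}, replacing $D_G,\kappa_G$ by $D_{G-v},\kappa_{G-v}$ on the right costs $\tO(1/n)$. Given $G-v$, the law of $\eta_x^{r+1}(G)$ is within total variation distance $\tO(1/n)$ of $\kappa_{G-v}$. So the right side is $\tO(1/n)$. Since $\Wa(\mu_G^{r+1},\kappa_G)=\int|D_G|$, the Cauchy--Schwarz inequality and \eqref{e:lip} give
\[
\|\Wa(\mu_G^{r+1},\mu^{r+1})\|_2\le3k^2\|\Wa(\mu_G^r,\mu^r)\|_2+\tO(n^{-1/2}).
\]
(Truncating $\mu^{r+1}$ costs only $O(n^{-10})$.) Iterate, and use the criterion after Definition~\ref{d:good}.
\end{proof}

\section{Contraction estimates}\label{s:contract}

In this section we compare the uniform measure on clusters with the surveys. We estimate a single cavity step for a fixed formula in \S\ref{ss:step}, and iterate it in \S\ref{ss:iterate}.

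Write $\av\cdot$ for the average over a uniformly random cluster $C$, or over an independent pair $C,C'$. A prime denotes evaluation at $C'$. Let $\xi_x(C)$ be the indicator that $x$ is frozen false in $C$. Given numbers $\eta_x\in[0,1)$, put $\bxi_x=\xi_x-\eta_x$, and for $j\ge0$ let
\[
c_j=\avg_x\bxi_x\eta_x^j,\qquad s_j=\avg_x\bxi_x\bxi_x'\eta_x^j,\qquad\|c\|^2=\sum_{j\ge0}\frac{c_j^2}{(j+1)^2},
\]
with $\|s\|$ defined like $\|c\|$. Our measure of error is
\begin{equation}\label{e:Delta}
\Delta=\avg_x\av{\bxi_x}^2+\avg_{x,y}\av{\bxi_x\bxi_y}^2+\av{\|c\|^2}=O(1).
\end{equation}
Write $\Delta_r(G)$ for this quantity when $\eta_x=\eta_x^r(G)$; it is zero by convention if $G$ is unsatisfiable. We use the cutoff $\chi(G)=\min\{1,(f(G)/\ell-1)_+\}$, which equals one when $f(G)\ge2\ell$.

\begin{ppn}[\bemph{main technical result}]\label{p:contract}
For $G=G^{[m]}$ and $r\le r_n$,
\[
\E[\chi(G)^2\Delta_r(G)]\le O(2^{-kr/5})+\tO(n^{-0.9}).
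\]
\end{ppn}

\subsection{One cavity step}\label{ss:step}
In this subsection $G$ is a fixed regular formula with $\Omega(G)\ge n^2$, and the $\eta_x$ have a good empirical law $\mu_G$, with moments $q_j$. We write $\E_*$ and $\P_*$ for averaging over new clauses. The letter $\theta$ denotes any quantity bounded by $k^{O(1)}(2/3)^k$. Put $\Delta_+=\Delta+1/n$.

For a clause $a$ let $u_a=\prod_{x\in a}\xi_x$, $\hu_a=\prod_{x\in a}\eta_x$ and $\omega_a=(\hu_a-u_a)/(1-\hu_a)$. For a new ideal variable, define $\Pi^\pm,z,\eta$ by \eqref{e:sp}, and let
\[
W^\pm=\prod_{a\in A^\pm}(1-u_a),\qquad w^\pm=\frac{W^\pm}{\Pi^\pm}=\prod_{a\in A^\pm}(1+\omega_a),\qquad p_\pm=\frac{\Pi^\pm}z,\qquad p_*=\frac{\Pi^+\Pi^-}z.
\]
The coefficients $p_\pm,p_*$ lie in $[0,1]$ and do not depend on the cluster. They satisfy $\eta=p_+-p_*=1-p_-$. The normalized indicator that a cluster survives, and its product with the centered indicator that the new literal is frozen false, are modeled by
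\begin{align}
S&=\max\{W^+,W^-\}/z=p_+w^++p_-w^--p_*w^+w^-,\label{e:S}\\
F&=(1-W^--\eta)S=p_+p_-\,(w^+-w^-)+p_-^2\,w^-(\Pi^+-W^+).\label{e:F}
\end{align}
Subscripts $1,2$ refer to two independent ideal variables. We define $\Pi^\circ$ and $w^\circ$ like $\Pi^+$ and $w^+$, but for a family of $\Pois((k-1)\alpha)$ random $k$-clauses.

\begin{lem}\label{l:step}
In this setting the following hold.
\begin{enumerate}[(a)]
\item Let $Z$ be $\av{S}$, $\av{S_1S_2}$, $\av{w^\circ}$, or $\av{1+\omega_a}$ for a random $k$-clause $a$. Then $\P_*(Z<1/8)\le\theta\Delta_+$ and $\E_*(Z-1)^2\le k^{O(1)}\Delta_+$.
\item $\E_*\av F^2+\E_*\av{F_1F_2}^2\le\theta\Delta_+$.
\item For every cluster and every $j\ge0$, $|\E_*[\eta^jF]|\le\theta\|c\|$.
\item For every cluster, $\E_*S-\E_*w^\circ=O_k(\|c\|^2+\Wa(\mu_G,\mu)^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
\step{Step 1. Poisson exponents.} Let
\[
Q_{j+1}=\avg_x\xi_x\eta_x^j=q_{j+1}+c_j,\qquad P_j=\avg_x\xi_x\xi'_x\eta_x^j=q_{j+2}+c_{j+1}+c'_{j+1}+s_j.
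\]
For $w=w^\pm$, the exponential formula for Poisson processes gives $\E_*w=e^g$ and $\E_*ww'=e^{g+g'+h}$. Expanding in powers of $\hu_a$, the exponents are
\begin{align*}
g&=d\,\E_*\omega_a=\sum_{j\ge0}g_j,& g_j&=d\,\E_*[\hu_a^j(\hu_a-u_a)]=-d\big(Q_{j+1}^{k-1}-q_{j+1}^{k-1}\big),\\
h&=d\,\E_*\omega_a\omega_a'=\sum_{j\ge0}(j+1)h_j,& h_j&=d\big(P_j^{k-1}-Q_{j+2}^{k-1}-(Q'_{j+2})^{k-1}+q_{j+2}^{k-1}\big).
\end{align*}
Since $G$ is regular and $\mu_G$ is good, $Q_1$ and $q_1$ lie in $[1/2-\sqrt\ep,1/2]$, and $Q_2,q_2,P_1\le1/4+\sqrt\ep$. If $C\ne C'$, then also $P_0\le1/4+\ep$. For $j\ge2$ we have $P_j,Q_{j+1}\le q_j$. So the mean value theorem gives
\begin{equation}\label{e:g}
|g_0|\le2k^2|c_0|,\qquad|g_j|\le\theta(j+1)^{-10}|c_j|\ \ (j\ge1),\qquad\sum_j|g_j|\le\min\{O(k^2)\|c\|,\ 1/100\}.
\end{equation}
For $C\ne C'$, a second-order expansion gives
\begin{equation}\label{e:h}
h_j=d(k-1)q_{j+2}^{k-2}\,s_j+O\big(\theta(j+1)^{-10}(s_j^2+c_{j+1}^2+(c_{j+1}')^2)\big).
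\end{equation}
The same estimates hold for the exponents $g^\circ,h^\circ$ of $w^\circ$.

\step{Step 2. Proof of (a) and (b).} Let $N=\|s\|^2+\|c\|^2+\|c'\|^2=O(1)$. Since $\av{s_j}=\avg_x\eta_x^j\av{\bxi_x}^2$ and $\av{s_j^2}=\avg_{x,y}\eta_x^j\eta_y^j\av{\bxi_x\bxi_y}^2$, we have $0\le\av{s_j}\le\Delta$ and $\av N=O(\Delta)$. Call a kernel $K(C,C')$ \bemph{small} if it is $O_k(1)$ on the diagonal, and off the diagonal
\[
K=\sum_j\kappa_js_j+O(\theta N)\qquad\text{for constants }|\kappa_j|\le\theta(j+1)^{-2}.
\]
The diagonal has mass at most $n^{-2}$, so a small kernel satisfies $|\av K|+\av{K^2}\le\theta\Delta_+$. Off the diagonal it is $O(\theta\sqrt N)$. It therefore stays small when multiplied by a kernel bounded by $O_k(1)$ that equals $1+O(k^2\sqrt N)$ off the diagonal. By \eqref{e:h}, the kernels $h$ and $h_0$ are small, and so are $e^{ih}-1$ for $i\le4$ and $e^{h_0}-1$.

If $w^{(i)}$ is a product of $i\le4$ independent copies of $w$, then $\av{w^{(i)}}$ has mean $\av{e^{ig}}$ and variance
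\[
\av{e^{i(g+g')}(e^{ih}-1)}\le\theta\Delta_+.
\]
By \eqref{e:g} the mean is at least $0.9$, and is within $O(k^2\sqrt\Delta)$ of one. By \eqref{e:S}, both $S$ and $S_1S_2$ are combinations of such products, with bounded coefficients that sum to one. This gives the second bound in (a). For the first, note that $S\ge w^\pm/2$ for the sign with the larger $\Pi^\pm$, and apply Chebyshev's inequality. The case of $w^\circ$ is the same. For a single clause, $\E_*\av{\omega_a}^2=\av{h^\circ}/((k-1)\alpha)$. This proves (a).

For (b), consider the two functions $J=w^+-w^-$ and $\tilde J=w^-(\Pi^+-W^+)$ that appear in \eqref{e:F}. With $\tilde g=g_0-g_1$, the exponential formula gives
\begin{align*}
K=\E_*JJ'&=2e^{g+g'}(e^h-1),\\
\tilde K=\E_*\tilde J\tilde J'&=e^{g+g'+h}\;\E_*[(\Pi^+)^2]\;\Big\{(e^{\tilde g}-1)(e^{\tilde g'}-1)+e^{\tilde g+\tilde g'}(e^{h_0}-1)\Big\}.
\end{align*}
Here $\E_*[(\Pi^+)^2]=\exp\{-d(2q_1^{k-1}-q_2^{k-1})\}=O(4^{-k})$, so both kernels are small. Now $\E_*\av J^2=\av K$ and $\E_*\av{J_1\tilde J_2}^2=\av{K\tilde K}$, and similarly for the other combinations. The coefficients in \eqref{e:F} are at most one and do not depend on the cluster, so (b) follows.

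\step{Step 3. Proof of (c).} Fix a cluster, and let $w_t^\pm=\prod_{a\in A^\pm}(1+t\omega_a)\ge0$ for $0\le t\le1$. Then
\[
\E_*w_t^\pm=e^{tg}=O(1),\qquad\E_*[\Pi^+w_t^+]=\exp\{-d((1-t)q_1^{k-1}+tQ_1^{k-1})\}=O(2^{-k}).
\]
Let $\Psi=\Psi(\Pi^+,\Pi^-)$ be $\eta^j$ times a product of at most two of $p_+,p_-,p_*$. Replace $\Pi^+$ by $\Pi^+(1-\hu)$, where $\hu$ is now complex with $|\hu|<1$. Then $z$ becomes $\Pi^-+\Pi^+(1-\Pi^-)(1-\hu)$, whose modulus is at least that of either summand. Hence
\[
|\eta|\le1,\qquad|p_-|\le1,\qquad|p_*|\le2\Pi^+,\qquad|p_+|\le3.
\]
If instead $\Pi^-$ is replaced, the symmetric bounds hold for $p_\pm,p_*$, and $|\eta|=|p_+|\,|1-\Pi^-(1-\hu)|\le1$.

Let $B$ be the resulting bound for $|\Psi|$ on the unit disc; it is $O(1)$ uniformly in $j$. By Cauchy's estimate, the coefficient of $\hu^i$ in $\Psi(\Pi^+(1-\hu),\Pi^-)/(1-\hu)$ is at most $(i+1)B$ in absolute value. Its constant coefficient is $\Psi$. So if $\Xi\ge0$ depends only on $A^-$, the Mecke formula and \eqref{e:g} give
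\begin{equation}\label{e:tilt}
\frac d{dt}\E_*[\Psi w_t^+\Xi]=d\,\E_*\big[\Psi(\Pi^+(1-\hu_a),\Pi^-)\,\omega_a\,w_t^+\Xi\big]=g_0\,\E_*[\Psi w_t^+\Xi]+O(\theta\|c\|)\,\E_*[Bw_t^+\Xi].
\end{equation}
The same holds with the signs exchanged.

Taking $\Psi=\eta^jp_+p_-$ and $\Xi=1$ gives $\E_*[\Psi w^\pm]=e^{g_0}\E_*\Psi+O(\theta\|c\|)$ for both signs. The main terms cancel in the first summand of \eqref{e:F}. The second summand is $p_-p_*w^-(1-w^+)$. For it we take $\Psi=\eta^jp_-p_*$, $\Xi=w^-$ and $B=2\Pi^+$. Then the right side of \eqref{e:tilt} is $O(k^22^{-k}\|c\|)$. This proves (c).

\step{Step 4. Proof of (d).} Let $S_t$ be the last expression in \eqref{e:S} with $w_t^\pm$ in place of $w^\pm$, so $S_0=1$. Recall that a new clause in $A^+$ multiplies $z$ by $1-\eta\hu_a$. By the Mecke formula and the symmetry between the signs,
\[
\frac d{dt}\E_*S_t=2d\,\E_*\bigg[\frac{\hu_a-u_a}{1-\eta\hu_a}\,(p_+w_t^+-p_*w_t^+w_t^-)\bigg]=2\sum_{j\ge0}g_j\,\E_*\big[\eta^j(p_+w_t^+-p_*w_t^+w_t^-)\big].
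\]
By \eqref{e:tilt}, the last expectation is $\hat q_{j+1}+O_k(\|c\|)$, where the $\hat q_j$ are the moments of $\Rec\mu_G$. Also $\E_*w^\circ=1+g^\circ+O_k(\|c\|^2)$, with $g^\circ=-(k-1)\alpha\sum_j(Q_{j+1}^k-q_{j+1}^k)$. Linearizing in the $c_j$, we obtain
\[
\E_*S-\E_*w^\circ=k(k-1)\alpha\sum_{j\ge0}q_{j+1}^{k-2}\,(q_{j+1}-\hat q_{j+1})\,c_j+O_k(\|c\|^2).
\]
Finally $|q_j-\hat q_j|\le(3k^2+1)\Wa(\mu_G,\mu)$ by \eqref{e:lip}, and (d) follows.
\end{proof}

\subsection{Iteration}\label{ss:iterate}
We first relate $S$ and $F$ to the true clusters. Let $G^+=G^{[m]}$ be obtained from $G=G^{[m-i]}$ by adding $i\in\{1,2\}$ variables, with literals $x_1,\ldots,x_i$. Take $\eta_x=\eta^r_x(G)$. Call $G$ \bemph{admissible} if it is regular and $\mu_G^r$ is good. This fails with probability $\tO(1/n)$. If $G$ is admissible and $\chi(G)>0$, then Lemma~\ref{l:step} applies. For $i=2$ we write $z=z_1z_2$, $Z=\av{S_1S_2}$ and $M=\av{F_1F_2}$. For $i=1$ we write $Z=\av S$ and $M=\av F$.

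Let $\beta$ be as in Proposition~\ref{p:product}, for the variables of the ideal clauses. Let $\mathcal E$ be the event that the coupling of \S\ref{ss:conv} succeeds, and that
\[
z\ge n^{-2\delta_0},\qquad\beta\le z/16,\qquad Z\ge1/8.
\]
Below, all expectations are restricted to admissible $G$, and $\chi=\chi(G)$. By \eqref{e:ztail}, Proposition~\ref{p:product} and Lemma~\ref{l:step}(a),
\begin{equation}\label{e:E}
\E[\chi^2;\mathcal E^c]\le\theta\,\E[\chi^2\Delta_r(G)]+\tO(1/n),\qquad\E[\beta/z;\mathcal E]\lesssim1/n.
\end{equation}
Suppose the coupling succeeds. A cluster with $S_j=0$ for some $j$ does not survive in $G^+$. If all $S_j\ne0$ and the cluster is a product on the variables of the new clauses, then it does survive, and $x_j$ is frozen false in the resulting cluster exactly when $W_j^-=0$. So on $\mathcal E$,
\begin{equation}\label{e:true}
\frac{\Omega(G^+)}{\Omega(G)}\in[zZ-\beta,\,zZ],\qquad\Big\langle\prod_{j\le i}(\xi_{x_j}-\eta_j)\Big\rangle_{G^+}=\frac MZ+O\Big(\frac\beta z\Big).
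\end{equation}
Here $\eta_j$ is the output of \eqref{e:sp} for the $j$-th ideal variable. By Lemma~\ref{l:surveys}(a),
\begin{equation}\label{e:ref}
\E|\eta^{r+1}_{x_j}(G^+)-\eta_j|\lesssim1/n.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:contract}]
Let $\bar\Delta_r(m)$ be the expectation to be bounded. Since $\bar\Delta_0=O(1)$, it suffices to prove
\begin{equation}\label{e:recursion}
\bar\Delta_{r+1}(m)\le2^{-k/5}\,\bar\Delta+\tO(n^{-0.9}),\qquad\bar\Delta=\max\{\bar\Delta_r(m-1),\bar\Delta_r(m-2)\}.
\end{equation}
By symmetry, each average over literals in $\Delta_{r+1}(G^+)$ may be evaluated at $x_1$, or at $(x_1,x_2)$. Pairs of literals on the same variable contribute $O(1/n)$, and inadmissible $G$ contributes $\tO(1/n)$. Write $\chi_+=\chi(G^+)$, so that $\chi_+\le\chi$.

For the first two terms of \eqref{e:Delta}, take $i=1$ and $i=2$ respectively. By \eqref{e:E}--\eqref{e:ref} and Lemma~\ref{l:step}(b), each contributes at most
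\[
O(1)\,\E[\chi^2(M^2+\one_{\mathcal E^c})]+\tO(1/n)\le\theta\bar\Delta+\tO(1/n).
\]

The third term equals $\sum_j(j+1)^{-2}\avg_{x,y}\eta_x^j\eta_y^j\av{\bxi_x\bxi_y}$, and its summands have both signs. Take $i=2$. We have $\sum_j(j+1)^{-2}\min\{1,jt\}=O(t\ln n+1/n)$, so by \eqref{e:ref} we may replace the surveys of $x_1,x_2$ by $\eta_1,\eta_2$ at cost $\tO(1/n)$. Put $M_j=\eta_1^j\eta_2^jM$. By \eqref{e:true}, the $j$-th summand contributes at most $(j+1)^{-2}$ times
\[
\E[\chi^2M_j]+\E\big[|\chi^2-\chi_+^2|\,|M|\big]+8\,\E\big[\chi^2|M|\,|Z-1|\big]+\E\big[\chi^2(1+|M|);\mathcal E^c\big]+\tO(1/n).
\]
We bound the four expectations in turn.
\begin{enumerate}[--]
\item By independence of the two new variables and Lemma~\ref{l:step}(c), $\E_*M_j=\av{(\E_*[\eta^jF])^2}\le\theta\Delta_r(G)$.
\item We have $|\chi^2-\chi_+^2|\,|M|\le\chi^2M^2+(\chi-\chi_+)^2$. By \eqref{e:collapse}, $\E(\chi-\chi_+)^2\lesssim\ell^{-2}=n^{-0.9}$.
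\item By the Cauchy--Schwarz inequality and Lemma~\ref{l:step}(a,b), $\E_*|M|\,|Z-1|\le\sqrt\theta\,\Delta_+$.
\item The last expectation is at most $\E[\chi^2M^2]+2\,\E[\chi^2;\mathcal E^c]$.
\end{enumerate}
The total is at most $\sqrt\theta\,\bar\Delta+\tO(n^{-0.9})$. Since $k^{O(1)}(2/3)^{k/2}\le2^{-k/5}$ for large $k$, this proves \eqref{e:recursion}.
\end{proof}

\section{The number of clusters}\label{s:count}

In \S\ref{ss:increments} we compute the increments of $f$, and in \S\ref{ss:mean} we sum them. In \S\ref{ss:clt} we prove Proposition~\ref{p:clt} and Theorem~\ref{t:clusters}. Unless stated otherwise, surveys are now taken at depth $r_n$, and we write $\mu_G=\mu_G^{r_n}$. Proposition~\ref{p:contract} and Lemma~\ref{l:surveys} give, for $G=G^{[m]}$,
\begin{equation}\label{e:final}
\E[\Delta(G);f(G)\ge2\ell]\lesssim n^{-0.9},\qquad\E\Wa(\mu_G,\mu)^2\lesssim1/n.
\end{equation}

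\subsection{Increments}\label{ss:increments}
\begin{proof}[Proof of Proposition~\ref{p:drift}]
Let $a$ be a random $k$-clause, and $X_a=-\ln(1-\hu_a)\in[0,\ln n]$. If $G$ is regular and satisfiable, then $\Omega(G\wedge a)/\Omega(G)=(1-\hu_a)Z$ exactly, with $Z=\av{1+\omega_a}$. If moreover $f(G)\ge2\ell$ and $Z\ge1/8$, then $f(G\wedge a)-f(G)+X_a=O(|Z-1|+1/n)$. Use Lemma~\ref{l:step}(a) and \eqref{e:final}, with \eqref{e:collapse} for the exceptional events, to get
\begin{equation}\label{e:clause}
\E\big[(f(G\wedge a)-f(G)+X_a)^2;f(G)\ge2\ell\big]\lesssim n^{-0.9}.
\end{equation}
The mean of $X_a$ given $G$ is $\Lambda(\mu_G)=\lambda+O(k\Wa(\mu_G,\mu))$. The proposition follows from \eqref{e:final}.
\end{proof}

\begin{lem}\label{l:ass}
We have $|\E f(G_{n,\alpha})-\E f(G_{n-1,\alpha})-\Phi(\alpha)|\lesssim n^{-0.9}+\P(f(G_{n,\alpha})<2\ell)$.
\end{lem}

\begin{proof}
Let $G=G^{[n-1]}$. Then $G_{n,\alpha}$ is $G$ with one more variable. Also $G_{n-1,\alpha}$ has the law of $G$ with a Poisson number of extra random $k$-clauses, of mean $(k-1)\alpha+O_k(1/n)$. Let $\mathcal A$ be the event that $G$ is admissible and $f(G)\ge2\ell$. By \eqref{e:collapse}, the contribution of $\mathcal A^c$ to either increment is within the stated error.

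Consider the new variable. On $\mathcal A\cap\mathcal E$, \eqref{e:true} gives
\[
f(G_{n,\alpha})-f(G)=\ln z+(Z-1)+O\big((Z-1)^2+\beta/z+1/n\big).
\]
By \eqref{e:E} and \eqref{e:final}, the error term has expectation $\tO(n^{-0.9})$, and $\P(\mathcal A\setminus\mathcal E)\lesssim n^{-0.9}$. On $\mathcal A\setminus\mathcal E$, each of the three other terms also contributes $\tO(n^{-0.9})$. This follows from \eqref{e:collapse} for the left side, from \eqref{e:ztail} for $\ln z$, and from the Cauchy--Schwarz inequality for $Z-1$. Hence
\[
\E[f(G_{n,\alpha})-f(G);\mathcal A]=\E\big[\E_*\ln z+\av{\E_*S}-1;\mathcal A\big]+\tO(n^{-0.9}).
\]
The same argument applies to the extra clauses, with $\Pi^\circ,w^\circ$ in place of $z,S$. It gives
\[
\E[f(G_{n-1,\alpha})-f(G);\mathcal A]=\E\big[-(k-1)\alpha\Lambda(\mu_G)+\av{\E_*w^\circ}-1;\mathcal A\big]+\tO(n^{-0.9}).
\]
The difference of the two integrands is $\Sigma_\alpha(\mu_G)+\av{\E_*S-\E_*w^\circ}$. By Lemmas~\ref{l:stationary} and~\ref{l:step}(d), this equals $\Phi(\alpha)+O_k(\Delta+\Wa(\mu_G,\mu)^2)$. Now apply \eqref{e:final}.
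\end{proof}

\subsection{The mean}\label{ss:mean}
\begin{ppn}\label{p:mean}
For $\albd\le\alpha\le\astar-n^{-0.1}$, we have $\E f(G_{n,\alpha})=n\Phi(\alpha)+O_k(n^{0.4})$ and $\P(f(G_{n,\alpha})<2\ell)\lesssim n^{-0.8}$.
\end{ppn}

\begin{proof}
The Poisson Poincar\'e inequality and \eqref{e:collapse} give $\Var f(G_{n,\alpha})\lesssim n$ throughout $I$. Write $e_n(\alpha)=\E f(G_{n,\alpha})-n\Phi(\alpha)$.

\step{Step 1. The lowest density.} By \cite{COP}, the formula $G_{n,\albd+1}$ is satisfiable with probability bounded away from zero. By \eqref{e:kill} this requires $G_{n,\albd}$ to have exponentially many clusters with probability bounded away from zero. So $\E f(G_{n,\albd})\ge c_kn$ for some $c_k>0$. Chebyshev's inequality gives $\P(f(G_{n,\albd})<2\ell)\lesssim1/n$. Summing Lemma~\ref{l:ass} over the number of variables, we get $e_n(\albd)=\tO(n^{0.1})$.

\step{Step 2. A rough estimate at higher densities.} We have $\frac d{d\alpha}\E f(G_{n,\alpha})=n\,\E\gamma(G_{n,\alpha})$. By Propositions~\ref{p:analytic}, \ref{p:collapse} and~\ref{p:drift},
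\[
|e_n'(\alpha)|\lesssim n^{0.55}+n\,\P(f(G_{n,\alpha})<2\ell).
\]
Suppose $\alpha\le\astar-n^{-1/4}$ and $|e_n(\alpha)|\le n^{0.6}$. Then Chebyshev's inequality gives
\begin{equation}\label{e:cheb}
\P(f(G_{n,\alpha})<2\ell)\lesssim\frac1{n(\astar-\alpha)^2}\le n^{-1/2},
\end{equation}
and so $|e_n'(\alpha)|\lesssim n^{0.55}$. Starting from Step 1, a continuity argument shows that $|e_n|$ cannot reach $n^{0.6}$ on $[\albd,\astar-n^{-1/4}]$. Thus \eqref{e:cheb} holds on this whole interval.

\step{Step 3. The sharp estimate.} Let $\alpha\le\astar-n^{-0.1}$. Then \eqref{e:cheb} applies at every size $n'\in[n^{0.4},n]$. By Lemma~\ref{l:ass},
\[
|e_{n'}(\alpha)-e_{n'-1}(\alpha)|\lesssim(n')^{-0.9}+n^{0.2}/n'.
\]
These errors sum to $\tO(n^{0.2})$. The initial value $e_{\lceil n^{0.4}\rceil}(\alpha)$ is trivially $O_k(n^{0.4})$.
\end{proof}

\subsection{Fluctuations}\label{ss:clt}
\begin{proof}[Proof of Proposition~\ref{p:clt}]
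Let $G=G_{n,\alpha_n}$. By Proposition~\ref{p:mean} it suffices to prove the limit law for $f(G)-\E f(G)$.

\step{Step 1. Local approximation of the increments.} For fixed $r$ and a $k$-clause $a$, put
\[
X_a^{(r)}(G)=\min\Big\{r,\ -\ln\Big(1-\prod_{x\in a}\eta_x^r(G)\Big)\Big\}.
\]
Propositions~\ref{p:contract} and~\ref{p:mean}, applied at depths $r$ and $r_n$, give $\limsup_n\E\avg_x(\eta_x^r-\eta_x^{r_n})^2=O(2^{-kr/5})$. For a good law $\E_*(1-\hu_a)^{-1}=O(1)$. So by Lemma~\ref{l:surveys}(b), the fourth moments of $X_a$ and $X_a^{(r)}$ are bounded uniformly in $r$ as $n\to\infty$. Combining these facts with \eqref{e:collapse} and \eqref{e:clause}, we find that for a random clause $a$,
\begin{equation}\label{e:local}
\lim_{r\to\infty}\limsup_{n\to\infty}\E\big(f(G\wedge a)-f(G)+X_a^{(r)}(G)\big)^2=0.
\end{equation}

\step{Step 2. Martingale approximation.} Rescale the arrival times of the clauses of $G$ to $[0,1]$, with filtration $(\mathcal F_s)$. For each of the $(2n)^k$ possible clauses $a$, let $\tilde N_a$ be its compensated arrival process. The martingale representation for Poisson functionals \cite{LP} reads
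\[
f(G)-\E f(G)=\sum_a\int_0^1\E[f(G\wedge a)-f(G)\mid\mathcal F_{s-}]\,d\tilde N_a(s).
\]
Let $\mathcal M^{(r)}$ be the same integral with $-X_a^{(r)}(G)$ in place of the increment. By the It\^o isometry, Jensen's inequality and \eqref{e:local}, the difference between the two is $o(\sqrt n)$ in $L^2$, as $n\to\infty$ followed by $r\to\infty$.

The martingale defining $\mathcal M^{(r)}$ has jumps of size at most $r$. Its predictable variation, divided by $n$, is
\[
\alpha_n\int_0^1\avg_a\E[X_a^{(r)}(G)\mid\mathcal F_s]^2\,ds=\alpha_n\int_0^1\E\Big[\avg_aX_a^{(r)}(G)\,X_a^{(r)}(G_s)\,\Big|\,\mathcal F_s\Big]ds,
\]
where $G_s$ is obtained from $G$ by resampling the clauses that arrive after time $s$. Color the clauses of $G\cup G_s$ by $0$, $1$ or $2$ according as they are shared, only in $G$, or only in $G_s$. The empirical law of depth-$r$ neighborhoods in this colored formula converges in probability to that of the tree in \S\ref{ss:explicit}. Each term of the average over $a$ is a bounded function of $k$ such neighborhoods. (On any fixed finite tree, the truncation at $1-1/n$ is inactive for large $n$.) So the display converges in $L^1$ to a constant $\tau_r^2$, and $\tau_r\to\tau(\alpha)$ by Proposition~\ref{p:tree}.

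The martingale central limit theorem \cite{Reb} gives $\mathcal M^{(r)}/\sqrt n\Rightarrow\mathcal N(0,\tau_r^2)$. Letting $r\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:clusters}]
The first claim is Proposition~\ref{p:clt}. By \eqref{e:final} and Proposition~\ref{p:mean}, $\avg_x(\av{\xi_x}-\eta_x^{r_n})^2\to0$ and $\Wa(\mu_G,\mu)\to0$ in probability. This gives the second claim.
\end{proof}

\begin{rmk}\label{r:distinct}
To treat clauses on $k$ distinct variables, condition on the event that no clause with a repeated variable arrives up to density $2^k\ln2$. This event has probability bounded below, so all convergences in probability above persist. Under the conditioning, the proper clauses still arrive as independent Poisson processes. Their terms in $\mathcal M^{(r)}$ form a martingale with the same limiting variation, and the other terms contribute $O_k(r)$. So Theorem~\ref{t:main} holds in this model too, with the same $\sigma$. Together with the bound $\Var H_n=O_k(n)$ of \cite{OAIb}, it gives $\E H_n=\astar n+o(\sqrt n)$ in this model.
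\end{rmk}

\end{document}
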